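\documentclass[10pt]{amsart}
\usepackage{amsmath,amssymb}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{remark}
\newtheorem{rem}{Remark}[section]
\numberwithin{equation}{section}

\newcommand{\C}{\mathbb C}
\newcommand{\D}{\mathbb D}
\newcommand{\R}{\mathbb R}
\newcommand{\T}{\mathbb T}
\newcommand{\Z}{\mathbb Z}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\SO}{\mathrm{SO}}
\newcommand{\id}{\operatorname{id}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\dist}{\operatorname{dist}}

\begin{document}

\title[Cocycles of non-zero degree]{Cocycles of non-zero degree with any number of frequencies}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study quasiperiodic $\SL(2,\R)$ cocycles which are not homotopic to a constant, over an arbitrary ergodic translation of a torus of any dimension, with no perturbative assumption. We show that a typical such cocycle is nonuniformly hyperbolic. In a monotonic family of smooth cocycles, analytic in the parameter, almost every cocycle with zero Lyapunov exponent is smoothly conjugate to rotations. Avila and Krikorian had obtained these results for one frequency, by renormalization. For analytic cocycles we prove more: along a monotonic family, the exponent is either identically zero or positive almost everywhere. In particular $L(R_\theta A)>0$ for almost every $\theta$, unless $A$ takes values in $\SO(2,\R)$. In place of renormalization we use a form of Kotani theory which controls every orbit of a strictly ergodic system.
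\end{abstract}

\setcounter{tocdepth}{1}
\maketitle
\tableofcontents

\section{Introduction}

Fix a compact metric space $X$, a homeomorphism $f$ of $X$ and an invariant probability measure $\mu$. A continuous map $A:X\to\SL(2,\R)$ generates a cocycle, whose iterates and Lyapunov exponent are
\[
A_n(x)=A(f^{n-1}x)\cdots A(x),\qquad
L(A)=\lim_{n\to\infty}\frac1n\int\ln\|A_n\|\,d\mu .
\]
The cocycle is \emph{conjugate to rotations} if $B(fx)A(x)B(x)^{-1}\in\SO(2,\R)$ for some $B:X\to\SL(2,\R)$. Our main concern is the quasiperiodic case, where $X=\T^d=\R^d/\Z^d$ and $f=f_\alpha$ is an ergodic translation $x\mapsto x+\alpha$. We write $R_\theta$ for the rotation of angle $2\pi\theta$.

Is the Lyapunov exponent typically positive? For cocycles homotopic to a constant the answer is in general no, because of KAM theory \cite{DS}. The other homotopy classes contain no constant cocycle to which KAM theory could be applied. For these classes Avila and Krikorian \cite{AK2} built a local theory, valid in all dimensions, around the notion of monotonicity. When $d=1$ they made it global by means of the renormalization scheme of \cite{AK1}, and concluded that the answer is yes. For analytic cocycles with $d=1$, Avila's theory of the acceleration \cite{A2} gives a second approach; see also the recent work of Xia and Xu \cite{XX} on acceleration and monotonicity.

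Both renormalization and the quantization of the acceleration are one-frequency tools. For $d\ge2$, outside the local regime, the general results we know of are the density of positive exponents \cite{A1} and the averaging formula of Herman and Avila--Bochi \cite{H,AB}. Neither prevents zero exponents from occurring with positive probability.

In this paper we obtain the global theory for every $d$ and every ergodic translation. The difficulty is that monotonicity must be checked at \emph{every} point of the torus, while Kotani theory gives information at \emph{almost every} point. Around a good point, a product of length $n$ is under control in a ball of radius about $1/n$. On the circle, $n$ iterates of such a ball can cover the whole space, and renormalization exploits this. On $\T^d$ they cover a set of volume $O(n^{1-d})$. We will get control of the remaining orbits from the neighboring values of the parameter.

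\subsection{Multidimensional cocycles non-homotopic to a constant}

To give a meaning to the word typical, choose $Y_1,Y_2,\dots$ spanning a dense subspace of $C^\infty(\T^d,\mathrm{sl}(2,\R))$, with $\sum\|Y_j\|_{C^j}<1$. For $\tau\in[-1,1]^{\mathbb N}$ put $Y_\tau=\sum\tau_jY_j$.

\begin{thm}\label{typical}
Let $d\ge1$ and let $f_\alpha$ be ergodic. A typical smooth cocycle over $f_\alpha$ which is not homotopic to a constant has positive Lyapunov exponent. Precisely, for every $A\in C^\infty(\T^d,\SL(2,\R))$ not homotopic to a constant,
\[
L(R_\theta Ae^{Y_\tau})>0
\]
for almost every $(\theta,\tau)$, with respect to the product of the uniform measures.
\end{thm}

By a \emph{monotonic family} we mean a family $A_\theta\in C^0(X,\SL(2,\R))$, with $\theta$ in an open interval $I$, such that
\begin{enumerate}
\item for some complex neighborhood $\mathcal U$ of $I$, the map $(\theta,x)\mapsto A_\theta(x)$ has a continuous extension to $\mathcal U\times X$ which is holomorphic in $\theta$;
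\item $\partial_\theta\arg(A_\theta(x)w)>0$ for all $\theta\in I$, $x\in X$ and $w\in\R^2\setminus\{0\}$.
\end{enumerate}
Examples are $R_\theta A$ and $AR_\theta$, for any $A$. Following \cite{AK2}, a $C^1$ cocycle $A$ over $f_\alpha$ is \emph{monotonic} if $\partial_s\arg(A(x+sl)w)>0$ for some $l\in\R^d$ and all $s$, $x$, $w$. It is \emph{premonotonic} if some iterate is $C^1$ conjugate to a monotonic cocycle. These are the cocycles described by the local theory. Theorem \ref{typical} is a consequence of the following dichotomy.

\begin{thm}\label{dichotomy}
Let $d\ge1$, let $f_\alpha$ be ergodic, and let $A_\theta$ be a monotonic family of $C^1$ cocycles which are not homotopic to a constant. For almost every $\theta$, either $L(A_\theta)>0$ or $A_\theta$ is premonotonic. If the $A_\theta$ are $C^r$, $r=\infty,\omega$, then for almost every $\theta$, either $L(A_\theta)>0$ or $A_\theta$ is $C^r$ conjugate to rotations.
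\end{thm}

\subsection{Analytic families}

In the analytic category the two alternatives cannot both occur with positive measure. The next result appears to be new even for $d=1$.

\begin{thm}\label{zeroone}
Let $d\ge1$, let $f_\alpha$ be ergodic, and let $A_\theta(x)$ be a monotonic family which is real analytic in $(\theta,x)$ and not homotopic to a constant. Then either $L(A_\theta)=0$ for every $\theta\in I$, or $L(A_\theta)>0$ for almost every $\theta\in I$.
\end{thm}

The formula of Herman and Avila--Bochi reads
\begin{equation}\label{HAB}
\int_0^1L(R_\theta A)\,d\theta=\int\ln\frac{\|A\|+\|A\|^{-1}}2\,d\mu .
\end{equation}
Unless $A$ is $\SO(2,\R)$-valued, it gives a set of $\theta$ of positive measure with positive exponent. Theorem \ref{zeroone} turns positive measure into full measure.

\begin{cor}\label{herman}
Let $f_\alpha$ be ergodic and let $A\in C^\omega(\T^d,\SL(2,\R))$ be non-homotopic to a constant. If $A$ is not $\SO(2,\R)$-valued, then $L(R_\theta A)>0$ for almost every $\theta$.
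\end{cor}

Constant cocycles show that the topological hypothesis is needed. In contrast with inductive methods such as Young's \cite{Y}, there is no largeness assumption and no frequency is excluded. Here is an application to orthogonal polynomials.

\begin{cor}\label{opuc}
Let $f_\alpha$ be ergodic, let $a:\T^d\to\{|z|<1\}$ be real analytic and not identically zero, and let $\beta$ be irrational. For almost every $(x,y)\in\T^d\times\T$, the measure on the unit circle with Verblunsky coefficients
\[
a_n=a(x+n\alpha)\,e^{2\pi i(\beta n^2+y)},\qquad n\ge0,
\]
is pure point, and its orthonormal polynomials decay exponentially at each atom.
\end{cor}

For constant $a$ the exponent can be computed explicitly. That case goes back to Kr\"uger \cite{Kr}; see \cite{CW} for its relation to electric quantum walks.

\subsection{Uniformity in the phase}

Our main tool involves no topological assumption and no smoothness in $x$. Recall that $f$ is \emph{strictly ergodic} if it is minimal and uniquely ergodic.

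\begin{thm}\label{equi}
Let $f$ be strictly ergodic and let $A_\theta$ be a monotonic family. For almost every $\theta$ with $L(A_\theta)=0$, there is an integrable map $S_\theta$ from $X$ to the positive definite matrices with the following property. Put $w_k=(A_\theta)_k(x)w$. For every continuous map $p$ from $X$ to the symmetric matrices,
\begin{equation}\label{equiformula}
\lim_{n\to\infty}\frac{\sum_{k=1}^n\langle p(f^kx)w_k,w_k\rangle}{\sum_{k=1}^n\|w_k\|^2}
=\frac{\int\tr(pS_\theta)\,d\mu}{\int\tr S_\theta\,d\mu},
\end{equation}
uniformly in $x\in X$ and $w\in\R^2\setminus\{0\}$.
\end{thm}

For almost every $x$, limits of this kind follow from Kotani theory and the ergodic theorem, as in the work of Avila, Last and Simon \cite{ALS}. What is new is that the limit holds for all $x$, uniformly. Unique ergodicity does not give this directly, because the conjugacy to rotations is only known to be square integrable. A priori, the weights $\|w_k\|^2$ along an exceptional orbit could concentrate near a null subset of $X$.

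\begin{rem}
Theorem \ref{zeroone} and the first part of Theorem \ref{dichotomy} are proved below for every strictly ergodic map which commutes with a circle action (Theorems \ref{premono} and \ref{zeroonegeneral}). This includes the skew-shift $(x,y)\mapsto(x+\alpha,y+x)$, for cocycles of non-zero degree in $y$.
\end{rem}

\begin{rem}
In two respects the results of \cite{AK2} for $d=1$ are not contained in ours. They allow $C^{2+\epsilon}$ dependence on $\theta$, where we ask for analyticity. They also show that each individual smooth cocycle of non-zero degree which is $L^2$-conjugate to rotations is smoothly so. We do not prove this for $d\ge2$, and we do not need it.
\end{rem}

\subsection{Structure of the paper}

Theorem \ref{equi} is proved in section \ref{sec2}. The main step is an upper bound, with the sharp constant and valid at every $x$, for products of length $n$ at the parameter $\theta+i/n$. Unique ergodicity gives the matching lower bound, which leaves no room for concentration. Passing from exponential growth rates to bounds at distance $1/n$ from the real axis is an idea found in M\'at\'e--Nevai--Totik \cite{MNT}, where it relies on a Szeg\H o condition. We only have information on a measurable set of parameters, and we use an estimate for subharmonic functions which is proved in Appendix \ref{app}.

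In section \ref{sec3} we use Theorem \ref{equi} to compare derivatives in the phase with derivatives in the parameter. This gives premonotonicity, after which the local theory of \cite{AK2} yields Theorems \ref{dichotomy} and \ref{typical}.

Section \ref{sec4} treats analytic families. By the previous results, a zero set of positive measure contains an interval. We complexify both the phase and the parameter, and show that the degree prevents this interval from having an endpoint in $I$.

\section{Kotani theory along every orbit}\label{sec2}

In this section $f$ is strictly ergodic and $A_\theta$ is a monotonic family. We write $z=\theta+it$, $A_{z,n}=(A_z)_n$, $L(z)=L(A_z)$ and
\[
Z=\{\theta\in I: L(\theta)=0\}.
\]
Theorem \ref{equi} is local in $\theta$. So we may shrink $I$, and take for $\mathcal U$ a thin rectangle over $I$ on which the estimates below are uniform. The letters $c,C$ denote positive constants.

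\subsection{Complexification}

For $\xi=a+ib\in\C^2$, with $a,b\in\R^2$, let $h(\xi)=\det(a,b)$. This Hermitian form is preserved by $\SL(2,\R)$. The coordinate $m=(\xi_1+i\xi_2)/(\xi_1-i\xi_2)$ identifies the set of complex lines on which $h$ is positive with the unit disk $\D$. Let $d_\D$ be the hyperbolic distance, of curvature $-1$. If $\xi$ spans $m\in\D$, put
\[
S(m)=\frac{aa^T+bb^T}{h(\xi)},\qquad
N(m)=\tr S(m)=\frac{\|\xi\|^2}{h(\xi)}=2\,\frac{1+|m|^2}{1-|m|^2}=2\cosh d_\D(0,m).
\]
Then $S$ is a bijection from $\D$ to the positive definite matrices of determinant one, and $S(0)=\id$. For $B\in\SL(2,\R)$,
\[
S(B\cdot m)=BS(m)B^T,\qquad d_\D(0,B\cdot0)=2\ln\|B\|.
\]
In particular $B\cdot m=0$ implies $N(m)=\|B\|^2+\|B\|^{-2}$.

For $Y\in\mathrm{sl}(2,\R)$, let $Y^\flat$ be the symmetric matrix with $\langle Y^\flat w,w\rangle=\det(w,Yw)$ for $w\in\R^2$. Define
\[
q_\theta(fx)=\big(\partial_\theta A_\theta(x)A_\theta(x)^{-1}\big)^\flat,\qquad
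Q_\theta(x,m)=\tr(q_\theta(x)S(m)).
\]
Monotonicity says that $q_\theta$ is positive definite, so $cN(m)\le Q_\theta(x,m)\le CN(m)$. A first order expansion in $t$ gives
\begin{equation}\label{expansion}
h(A_z(x)^{-1}\xi)=h(\xi)-t\langle q_\theta(fx)\xi,\xi\rangle+O(t^2\|\xi\|^2).
\end{equation}
Hence $A_z(x)$ maps $\overline\D$ into $\D$ for $t>0$, and $A_z(x)^{-1}$ does so for $t<0$.

We recall the standard consequences (see \cite[section 2]{AK2} or \cite[section 2]{A1}). For $t\ne0$ the cocycle is uniformly hyperbolic. It has a unique continuous invariant section $m(z,\cdot):X\to\D$, which is holomorphic in $z$. The function $L$ is subharmonic in $\mathcal U$ and harmonic off the real axis.

Locally, $L$ is therefore the sum of a harmonic function and the logarithmic potential of a finite measure $\sigma$ on $\R$. Thus
\begin{equation}\label{riesz}
L(\theta+it)-L(\theta)=\frac12\int\ln\Big(1+\frac{t^2}{(\theta-s)^2}\Big)d\sigma(s)+O(t).
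\end{equation}
This tends to $0$ with $t$ for every $\theta$. It is $O(t)$ wherever the maximal function of $\sigma$ is finite, hence for almost every $\theta$.

Let $\xi^0$ span $m(z,x)$, and let $\xi^k=A_{z,k}(x)\xi^0$. By \eqref{expansion},
\begin{equation}\label{ratio}
\frac{h(\xi^{k-1})}{h(\xi^k)}=1-t(1+O(t))\,Q_\theta(f^kx,m(z,f^kx)).
\end{equation}
The left side is positive, so
\begin{equation}\label{crude}
N(m(z,x))\le C/t\qquad\text{for }t>0.
\end{equation}

\subsection{$L^2$-estimates}

Write $m_\theta(x)=\lim_{t\to0}m(\theta+it,x)$ whenever this \emph{two-sided} limit exists and lies in $\D$. A measurable field $S'$ of symmetric matrices on $X$ is \emph{invariant} if $S'(fx)=A_\theta(x)S'(x)A_\theta(x)^T$ almost everywhere.

The next lemma is classical Kotani theory (\cite{Ko,DeS}, \cite[Theorem 1.7]{AK2}), supplemented by a uniqueness statement. We include a proof of the form we need.

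\begin{lemma}\label{kotani}
For almost every $\theta\in Z$ the following holds.
\begin{enumerate}
\item The limit $m_\theta(x)$ exists for almost every $x$, and $S_\theta=S\circ m_\theta$ is integrable and invariant.
\item Every invariant field of symmetric matrices is a constant multiple of $S_\theta$.
\item With $\lambda(\theta)=\int\tr(q_\theta S_\theta)\,d\mu$, we have $2L(\theta+it)\le\lambda(\theta)t+o(t)$ as $t\to0+$.
\end{enumerate}
\end{lemma}

\begin{proof}
Take logarithms in \eqref{ratio}, sum over $1\le k\le n$, integrate, and let $n\to\infty$. For fixed $z$ the ratio $h(\xi^k)/\|\xi^k\|^2$ is bounded away from $0$ and $\infty$. So for both signs of $t$ we get
\[
\int\ln\big(1+c|t|N(m(z,x))\big)\,d\mu(x)\le2L(z).
\]
By the theorems of Fatou and Fubini, for almost every $\theta\in Z$ the one-sided limits $m^\pm(x)=m(\theta\pm i0,x)\in\overline\D$ exist for almost every $x$. They are invariant sections. We may assume $L(\theta+it)=O(t)$. Dividing by $|t|$ and using Fatou's lemma, we find that $m^\pm\in\D$ almost everywhere and $\int N(m^\pm)\,d\mu<\infty$.

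Choose a measurable $B$ with $B(x)\cdot m^+(x)=0$. It is square integrable and conjugates $A_\theta$ to rotations. If $S'$ is invariant, the eigenvalues of $BS'B^T$ are almost everywhere constant, by ergodicity. If they are equal, $S'$ is a multiple of $S(m^+)$. If not, we compose $B$ with rotations so that $BS'B^T$ becomes a constant diagonal matrix, and then
\begin{equation}\label{cobound}
B(fx)A_\theta(x)B(x)^{-1}=\pm\id\quad\text{almost everywhere}.
\end{equation}

We claim that \eqref{cobound} has a square integrable solution for at most countably many $\theta$. Otherwise, since $\R\times L^2$ is separable, there are solutions $(\theta_j,B_j)$ converging to a solution $(\theta,B)$, with $\theta_j\ne\theta$. Fix a small $\eta>0$, let $n_j$ be the integer part of $\eta/|\theta_j-\theta|$, and consider
\[
P_j(x)=B(f^{n_j}x)A_{\theta_j,n_j}(x)B(x)^{-1}=\pm(BB_j^{-1})(f^{n_j}x)\,(B_jB^{-1})(x).
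\]
The last expression shows that the distance from $P_j$ to $\{\pm\id\}$ tends to $0$ in measure. On the other hand,
\[
\pm B(fx)A_{\theta_j}(x)B(x)^{-1}=\id+(\theta_j-\theta)Y(fx)+O\big(|\theta_j-\theta|^2\|B(fx)\|^2\big),
\]
where
\begin{equation}\label{defY}
Y(fx)=B(fx)\,\partial_\theta A_\theta(x)A_\theta(x)^{-1}B(fx)^{-1}
\end{equation}
is integrable. Expand the product and apply Birkhoff's theorem. For almost every $x$ and all large $j$ we get $\pm P_j(x)=\id\pm\eta\int Y d\mu+O(\eta^2)$, with a constant independent of $x$ and $\eta$. Since $Y^\flat$ is positive definite, $\int Yd\mu\ne0$. For small $\eta$ this is a contradiction, and the claim follows.

Outside this countable set, every invariant field is a multiple of $S(m^+)$. In particular $m^-=m^+$. This proves (1) and (2).

For (3), let $B\cdot m_\theta=0$ and define $Y$ by \eqref{defY}. By subadditivity, and since $B$ conjugates $A_\theta$ to rotations,
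\[
L(\theta+it)\le\int\ln\|B(fx)A_{\theta+it}(x)A_\theta(x)^{-1}B(fx)^{-1}\|\,d\mu(x).
\]
The integrand is at most $Ct\|B(fx)\|^2$. The Hermitian part of $iY$ has eigenvalues $\pm\frac12\tr Y^\flat=\pm\frac12\tr(q_\theta S_\theta)$. So the integrand, divided by $t$, tends to $\frac12\tr(q_\theta S_\theta)(fx)$, and dominated convergence applies.
\end{proof}

Call $x$ \emph{regular} if $m_\theta(x)$ exists for almost every $\theta\in Z$. The regular points form an invariant set of full measure. They are dense, because $\mu$ has full support.

Fix $\theta_0\in I$ and $r_0>0$ such that the closed disk of radius $r_0$ about $\theta_0$ lies in $\mathcal U$. Let $D^+$ be its open upper half, and let $\omega_z$ be the harmonic measure of $D^+$ at $z$. The following inequality is in the spirit of the value distribution estimates of Breimesser--Pearson and Remling \cite{BP,R}. What matters for us is that its right side does not depend on $x$.

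\begin{lemma}\label{value}
For every regular $x$ and every $z_0\in D^+$,
\[
\int_Z\big(\cosh d_\D(m_\theta(x),m(z_0,x))-1\big)\,d\omega_{z_0}(\theta)\le1-\omega_{z_0}(Z).
\]
\end{lemma}

\begin{proof}
Let $\phi(z)=B\cdot m(z,x)$, with $B\in\SL(2,\R)$ chosen so that $\phi(z_0)=0$. Then $\psi(z)=\phi(z)\overline{\phi(\bar z)}$ is a holomorphic map from $D^+$ to $\D$. The positive harmonic function $\Re\frac{1+\psi}{1-\psi}$ equals $1$ at $z_0$. At almost every $\theta\in Z\cap\partial D^+$, its boundary value is $\cosh d_\D(0,B\cdot m_\theta(x))$. A positive harmonic function dominates the Poisson integral of its boundary values, and this gives the result.
\end{proof}

\subsection{A sharp uniform bound}

The following proposition is proved in Appendix \ref{app}.

\begin{prop}\label{subharmonic}
Let $Z\subset\R$ be any measurable set. Almost every $\theta_0\in Z$ has the following property. Let $D$ be a closed disk centered at $\theta_0$, and let $t_n,\kappa_n$ be positive numbers tending to $0$. Let $v_n\ge0$ be uniformly bounded continuous functions on $D$, subharmonic in the interior, with $v_n(\bar z)=v_n(z)$. Assume that
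\begin{enumerate}
\item $v_n(\theta)\le\kappa_n\sqrt{t_n(t_n+|\theta-\theta_0|)}$ for all $\theta\in Z\cap D$ outside a set of measure at most $\kappa_nt_n$;
\item $\limsup v_n\le L$ pointwise in the open upper half of $D$, where $L$ is a non-negative harmonic function there.
\end{enumerate}
Then $v_n(\theta_0+it_n)\le L(\theta_0+it_n)+o(t_n)$.
\end{prop}

\begin{prop}\label{sharp}
For almost every $\theta_0\in Z$, with $z_n=\theta_0+i/n$,
\[
\limsup_{n\to\infty}\ \sup_{x\in X}\ \frac1n\sum_{k=1}^nQ_{\theta_0}(f^kx,m(z_n,f^kx))\le\lambda(\theta_0).
\]
\end{prop}

\begin{proof}
Let $\theta_0$ be a density point of $Z$ to which Lemma \ref{kotani} and Proposition \ref{subharmonic} apply. For fixed $n$ the sum is continuous in $x$. It is therefore enough to bound it along an arbitrary sequence of regular points $x_n$.

Choose $B_n,B_n'\in\SL(2,\R)$ taking $m(z_n,x_n)$ and $m(z_n,f^nx_n)$, respectively, to $0$. Put
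\[
u_n(z)=\ln\|B_n'A_{z,n}(x_n)B_n^{-1}\|,\qquad v_n=u_n/n,\qquad t_n=1/n.
\]
We check the hypotheses of Proposition \ref{subharmonic} on the disk $D$ of radius $r_0/2$. The $v_n$ are non-negative, continuous, symmetric and subharmonic. By \eqref{crude}, $B_n$ and $B_n'$ have norm $O(\sqrt n)$, so the $v_n$ are uniformly bounded. Over a uniquely ergodic map, $\limsup\frac1n\sup_x\ln\|A_{z,n}(x)\|\le L(z)$ (see \cite{F}). This gives hypothesis (2).

For almost every $\theta\in Z$, the real matrix $A_{\theta,n}(x_n)$ takes $m_\theta(x_n)$ to $m_\theta(f^nx_n)$. By the triangle inequality,
\[
2u_n(\theta)\le d_\D\big(m_\theta(x_n),m(z_n,x_n)\big)+d_\D\big(m_\theta(f^nx_n),m(z_n,f^nx_n)\big).
\]
Lemma \ref{value} and the convexity of $\cosh$ give
\[
\frac1{24}\int_Zu_n^4\,d\omega_{z_n}\le\int_Z(\cosh u_n-1)\,d\omega_{z_n}\le1-\omega_{z_n}(Z)=:\delta_n .
\]
Here $\delta_n\to0$, since $\theta_0$ is a density point. On $D\cap\R$, the density of $\omega_{z_n}$ is at least $cn(1+n|\theta-\theta_0|)^{-2}$. So the set of $\theta\in Z\cap D$ with $u_n(\theta)>\kappa(1+n|\theta-\theta_0|)^{1/2}$ has measure at most $C\delta_n\kappa^{-4}/n$. Taking $\kappa_n=(C\delta_n)^{1/5}$ we obtain hypothesis (1).

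Proposition \ref{subharmonic} and Lemma \ref{kotani}(3) now give
\[
2u_n(z_n)\le2nL(z_n)+o(1)\le\lambda(\theta_0)+o(1).
\]
Finally we use \eqref{ratio}, the inequality $s\le-\ln(1-s)$, and the fact that $h(\xi)=\frac12\|\xi\|^2$ on the line $m=0$:
\[
\frac{1-C/n}n\sum_{k=1}^nQ_{\theta_0}(f^kx_n,m(z_n,f^kx_n))
\le\ln\frac{h(\xi^n)}{h(\xi^0)}=\ln\frac{\|B_n'\xi^n\|^2}{\|B_n\xi^0\|^2}\le2u_n(z_n).\qedhere
\]
\end{proof}

\subsection{Proof of Theorem \ref{equi}}

Fix $\theta$ as in Lemma \ref{kotani} and Proposition \ref{sharp}. Write $Q=Q_\theta$, $\lambda=\lambda(\theta)$ and $z_n=\theta+i/n$. Take any sequence of triples $(n,x,w)$ with $n\to\infty$; we omit the dependence of $x$ and $w$ on $n$ from the notation. It suffices to prove \eqref{equiformula} along a subsequence. Put $m_k=m(z_n,f^kx)$ and $N_k=N(m_k)$.

\smallskip\noindent\emph{Step 1: the $N_k$ are uniformly integrable.}
By Proposition \ref{sharp}, the probability measures
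\[
\nu_n=\frac1n\sum_{k=1}^n\delta_{(f^kx,m_k)}
\]
on $X\times\D$ are tight. Along a subsequence they converge to a probability measure $\nu$ with $\int Q\,d\nu\le\lambda$. Since $A_{z_n}\to A_\theta$ uniformly, $\nu$ is invariant under $(y,m)\mapsto(fy,A_\theta(y)\cdot m)$. By unique ergodicity it projects to $\mu$. Let $\nu_y$ be its conditional measures.

The field $S'(y)=\int S(m)\,d\nu_y(m)$ is invariant, so $S'=bS_\theta$ for a constant $b$. If $B\cdot m_\theta(y)=0$, then
\[
2b=\tr(BS'(y)B^T)=\int N(B\cdot m)\,d\nu_y(m)\ge2.
\]
It follows that $\int Q\,d\nu=b\lambda\ge\lambda\ge\limsup\int Q\,d\nu_n$. Subtracting the integrals of the bounded continuous function $\min(Q,K)$, we get
\[
\limsup_{n\to\infty}\int(Q-K)_+\,d\nu_n\le\int(Q-K)_+\,d\nu=:\epsilon(K),
\]
and $\epsilon(K)\to0$ as $K\to\infty$. Since $N$ is comparable to $Q$, we conclude that
\begin{equation}\label{ui1}
\sum_{k=1}^nN_k\le Cn,\qquad\max_{1\le k\le n}N_k=o(n),
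\end{equation}
and that for every continuous $\varphi:X\to[0,1]$ and every $K>0$,
\begin{equation}\label{ui2}
\limsup_{n\to\infty}\frac1n\sum_{k=1}^n\varphi(f^kx)N_k\le CK\int\varphi\,d\mu+C\epsilon(K).
\end{equation}

\smallskip\noindent\emph{Step 2: return to the real parameter.}
Choose $G_k\in\SL(2,\R)$ with $G_k\cdot m_k=0$, so that $\|G_k\|^2\le N_k$. With the cocycles evaluated at $f^{k-1}x$,
\[
G_kA_\theta G_{k-1}^{-1}\cdot0=G_kA_\theta A_{z_n}^{-1}G_k^{-1}\cdot0,\qquad
G_kA_\theta A_{z_n}^{-1}G_k^{-1}=\id+O(N_k/n).
\]
The error is uniformly small, by \eqref{ui1}. Hence $\ln\|G_kA_\theta G_{k-1}^{-1}\|\le CN_k/n$, and the sum of these numbers over $1\le k\le n$ is bounded. Normalize $w$ by $\|G_0w\|=1$. Then $c\le\|G_kw_k\|\le C$, so $c/N_k\le\|w_k\|^2\le CN_k$. By \eqref{ui1} and the Cauchy--Schwarz inequality,
\begin{equation}\label{compare}
\sum_{j=1}^n\|w_j\|^2\ge cn,\qquad
\frac{\|w_k\|^2}{\sum_{j=1}^n\|w_j\|^2}\le C\,\frac{N_k}n\quad(1\le k\le n).
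\end{equation}

\smallskip\noindent\emph{Step 3: identification of the limit.}
Along a further subsequence, the matrix valued measures
\[
\Sigma_n=\frac{\sum_{k=1}^nw_kw_k^T\,\delta_{f^kx}}{\sum_{k=1}^n\|w_k\|^2}
\]
converge weakly to a measure $\Sigma$. Its values are positive semidefinite and its trace is a probability measure. By \eqref{ui2} and \eqref{compare}, $\tr\Sigma$ gives mass at most $C\epsilon(K)$ to each compact $\mu$-null set, for every $K$. So $\Sigma$ has a density $S''$ with respect to $\mu$.

Let $p$ be continuous and put $\tilde p=A_\theta^T(p\circ f)A_\theta$. The difference between $\int\tr(\tilde p\,d\Sigma_n)$ and $\int\tr(p\,d\Sigma_n)$ consists of two boundary terms, which tend to $0$ by \eqref{ui1} and \eqref{compare}. Hence $S''$ is invariant. By Lemma \ref{kotani}(2), $S''=S_\theta/\int\tr S_\theta\,d\mu$, which is \eqref{equiformula}.\qed

\section{Premonotonicity}\label{sec3}

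Assume now that the strictly ergodic map $f$ commutes with a continuous circle action $g_s:X\to X$, $s\in\R/\Z$. By unique ergodicity, the action preserves $\mu$. Define $\deg A$ as the $\mu$-average of the degree of the loop $s\mapsto A(g_sx)$ in $\SL(2,\R)$, where $s\mapsto R_s$ has degree one. It is constant along continuous families, and it changes sign if the action is reversed. We say that $A$ is $C^1$ \emph{along the action} if $\dot A(x)=\partial_sA(g_sx)|_{s=0}$ exists and is continuous.

\begin{thm}\label{premono}
Let $A_\theta$ be a monotonic family of cocycles which are $C^1$ along the action, with $\deg A_\theta>0$. For almost every $\theta\in Z$ there is $n_0$ such that
\[
\partial_s\arg\big(A_{\theta,n}(g_sx)w\big)>0
\]
for all $n\ge n_0$, $s\in\R/\Z$, $x\in X$ and $w\in\R^2\setminus\{0\}$.
\end{thm}

\begin{proof}
It is enough to consider $s=0$. Put $w_k=A_{\theta,k}(g_sx)w$ and $p_\theta(fx)=(\dot A_\theta(x)A_\theta(x)^{-1})^\flat$. The Leibniz rule and the invariance of the determinant give, at $s=0$,
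\[
\|w_n\|^2\,\partial_s\arg w_n=\sum_{k=1}^n\langle p_\theta(f^kx)w_k,w_k\rangle,\qquad
\|w_n\|^2\,\partial_\theta\arg w_n=\sum_{k=1}^n\langle q_\theta(f^kx)w_k,w_k\rangle.
\]
Apply Theorem \ref{equi} to $p_\theta$ and to $q_\theta$. For almost every $\theta\in Z$ we get a real number $b(\theta)$ such that
\begin{equation}\label{slope}
\frac{\partial_s\arg w_n}{\partial_\theta\arg w_n}\longrightarrow b(\theta)\qquad\text{uniformly in }x\text{ and }w.
\end{equation}
The denominator is positive, so it remains to show that $b(\theta)>0$ almost everywhere on $Z$.

Fix $w$ and let $\rho_n(\theta)=\frac1n\int\partial_\theta\arg w_n\,d\mu(x)>0$. Since the action preserves $\mu$, we may average over $s$ to find $\int\partial_s\arg w_n\,d\mu=2\pi n\deg A_\theta$. Thus \eqref{slope} gives
\begin{equation}\label{degree}
2\pi\deg A_\theta=(b(\theta)+o(1))\,\rho_n(\theta).
\end{equation}
Let $J\subset I$ be a compact interval. For each $y\in X$, the action of $A_\theta(y)$ on arguments has a lift to $\R$, continuous in $\theta\in J$, which moves points by at most a constant independent of $y$. So $\arg w_n$ increases by at most $Cn$ along $J$, and $\int_J\rho_n\,d\theta\le C$. By Fatou's lemma, $\liminf\rho_n(\theta)<\infty$ for almost every $\theta$. For such $\theta$, \eqref{degree} forces $b(\theta)>0$.
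\end{proof}

\subsection{Proof of Theorem \ref{dichotomy}}

An ergodic translation is strictly ergodic. The $A_\theta$ are homotopic to $x\mapsto R_{\langle l,x\rangle}$ for some $l\in\Z^d\setminus\{0\}$. For the action $g_sx=x+sl$ we have $\deg A_\theta=\|l\|^2>0$. By Theorem \ref{premono}, $A_\theta$ has a monotonic iterate for almost every $\theta\in Z$. The second statement then follows from \cite[Theorem 1.1]{AK2}: a premonotonic $C^r$ cocycle, $r=\infty,\omega$, with zero Lyapunov exponent is $C^r$ conjugate to rotations.\qed

\subsection{Nonuniform hyperbolicity for typical cocycles}

We use one more result of the local theory \cite[Theorems 1.4, 1.5 and section 3.5]{AK2}. Over an ergodic translation, the premonotonic cocycles form an open subset of $C^\infty(\T^d,\SL(2,\R))$. On this set $L$ is a $C^\infty$ function, and $D^2L\neq0$ at each of its zeros.

\begin{proof}[Proof of Theorem \ref{typical}]
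By Theorem \ref{dichotomy} and Fubini's theorem, almost every zero $(\theta,\tau)$ of $L(R_\theta Ae^{Y_\tau})$ corresponds to a premonotonic cocycle. Fix such a zero. The derivative of the exponential map is invertible at matrices of norm less than one. So the Hessian of $Y\mapsto L(R_\theta Ae^Y)$ at $Y_\tau$ is non-zero. It is positive semidefinite, because $L\ge0$. Its null vectors thus form a proper closed subspace, which misses some $Y_j$. In other words, $\partial_{\tau_j}^2L>0$ at $(\theta,\tau)$.

For each $j$, the premonotonic zeros with $\partial_{\tau_j}^2L>0$ are isolated on every line parallel to the $\tau_j$-axis. By Fubini's theorem they form a null set.
\end{proof}

\section{Analytic families: propagation of zero exponents}\label{sec4}

We keep the setting of section \ref{sec3}. With the action $g_sx=x+sl$ used above, Theorem \ref{zeroone} is a particular case of the following.

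\begin{thm}\label{zeroonegeneral}
Let $A_\theta$ be a monotonic family with $\deg A_\theta\ne0$. Assume that $A_\theta(g_sx)$ extends to a continuous map $A(z,s,x)$ on $\mathcal V\times X$, holomorphic in $(z,s)$, where $\mathcal V$ is a neighborhood of $I\times\R/\Z$ in $\C\times\C/\Z$. Then either $Z=I$ or $Z$ has measure zero.
\end{thm}

Reversing the action if necessary, we assume that $\ell=2\pi\deg A_\theta$ is positive. We also assume that $Z$ has positive measure.

Take a density point $\theta_0$ of $Z$ to which Theorem \ref{premono} applies. For some $n$ and all $\theta$ near $\theta_0$, the loop $s\mapsto A_{\theta,n}\circ g_s$ of cocycles over $f^n$ is monotonic in $s$. Each cocycle in this loop has exponent $nL(\theta)$. By \cite[Theorem 2.2, proved in section 2.3 for a general base]{AK2}, the average of the Lyapunov exponent over an analytic monotonic loop is an analytic function of any additional analytic parameter. Hence $L$ is real analytic on an interval around $\theta_0$, and so it vanishes there.

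Thus $Z$ has non-empty interior. To get $Z=I$, it is enough to show that an endpoint in $I$ of an open interval contained in $Z$ is an interior point of $Z$. We treat a right endpoint, the other case being symmetric, and we place it at $0$. Choose $r_0,y_0>0$ so that $(-r_0,0)\subset Z$ and everything is defined for $|z|\le r_0$ and $|\Im s|\le y_0$.

\subsection{Complexifying the phase}

For real $s'$ we have $A(z,s+s',x)=A(z,s,g_{s'}x)$. So the Lyapunov exponent of $A(z,s,\cdot)$ depends only on $z$ and $y=\Im s$, and we denote it by $L(z,y)$. It is plurisubharmonic in $(z,s)$, hence convex in $y$. Moreover $L(\bar z,-y)=L(z,y)$. Let
\[
\Omega=\{|z|<r_0\}\setminus[0,r_0).
\]
Square roots and powers are taken with the principal branch.

The next lemma quantifies the analytic continuation of invariant sections through an interval of zero exponents, which is familiar from \cite{CJ} and \cite{AJ}.

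\begin{lemma}\label{strip}
There are continuous functions $H:\Omega\to(0,y_0)$ and $\chi:\Omega\to\R$ such that
\begin{equation}\label{affine}
L(z,y)=|\chi(z)+\ell y|\qquad\text{for }z\in\Omega,\ |y|<H(z).
\end{equation}
Moreover $H(z)\ge c\,\Re\sqrt{-z}$ near $0$, and $\chi(z)=L(z)>0$ when $\Im z>0$.
\end{lemma}

\begin{proof}
For regular $x$, the bounded function $m(\cdot,x)$ has the same limits from above and from below at almost every point of $(-r_0,0)$. By Morera's theorem it extends to a holomorphic map $\Omega\to\D$. Regular points are dense, so by Vitali's theorem this holds for every $x$, and the extension is continuous in $(z,x)$. The Fourier coefficients
\[
\hat m_k(z,x)=\int_0^1m(z,g_sx)e^{-2\pi iks}\,ds
\]
are holomorphic in $\Omega$ and bounded by $1$.

Fix a closed disk $K$ in the upper half of $\Omega$. For some $y_1\in(0,y_0)$, the matrices $A(z,s,x)$ with $z\in K$ and $|\Im s|\le y_1$ map $\overline\D$ into $\D$. Their invariant sections extend $s\mapsto m(z,g_sx)$ holomorphically, with values in $\D$. So $|\hat m_k|\le e^{-2\pi|k|y_1}$ on $K$.

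Let $H$ equal $y_1$ on $K$, and let it be harmonic in $\Omega\setminus K$, with boundary values $y_1$ on $\partial K$ and $0$ on $\partial\Omega$. By the maximum principle, $|\hat m_k(z,x)|\le e^{-2\pi|k|H(z)}$ in $\Omega$. In the coordinate $\sqrt{-z}$ the domain $\Omega$ is a half disk, and Hopf's lemma gives $H\ge c\,\Re\sqrt{-z}$ near $0$.

Summing the Fourier series, we extend $m(z,g_sx)$ to a continuous complex valued function $m(z,s,x)$, holomorphic on $\{z\in\Omega,\ |\Im s|<H(z)\}$. Let us write matrices in the coordinates $(\xi_1+i\xi_2,\xi_1-i\xi_2)$. By analytic continuation in $s$,
\[
A(z,s,x)\begin{pmatrix}m(z,s,x)\\1\end{pmatrix}=\tau(z,s,x)\begin{pmatrix}m(z,s,fx)\\1\end{pmatrix},
\]
where $\tau$ is holomorphic in $(z,s)$. It does not vanish, since $A$ is invertible. The cocycle is thus continuously conjugate to a triangular one with diagonal $(\tau,\tau^{-1})$. By ergodicity,
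\[
L(z,\Im s)=\Big|\int\ln|\tau(z,s,x)|\,d\mu(x)\Big|.
\]
The integral does not depend on $\Re s$, so we may average over $\Re s$. By Jensen's formula, it is an affine function of $\Im s$. Its slope is $-2\pi$ times the $\mu$-average of the winding number of $s\mapsto\tau(z,s,x)$, $s\in\R/\Z$.

This winding number does not depend on $z\in\Omega$, and we compute it for real $z<0$. There $A=\left(\begin{smallmatrix}a&b\\ \bar b&\bar a\end{smallmatrix}\right)$ with $|b|<|a|$, and $\tau=\bar a+\bar bm$ with $|m|<1$. So $\tau$ has the winding number of $\bar a$, which is minus the degree. The slope is therefore $\ell$, and \eqref{affine} holds with $\chi(z)=\int\ln|\tau(z,0,x)|\,d\mu$. Finally, $\chi(z)>0$ for $\Im z>0$, by \eqref{ratio}.
\end{proof}

Kiselman's minimum principle \cite{Ki} states that if a plurisubharmonic function of $(z,s)$, on the product of a disk and a horizontal strip, does not depend on $\Re s$, then its infimum over $s$ is subharmonic in $z$. Hence
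\[
U(z)=\inf_{0<y<y_0}\Big(\frac{L(z,y)+L(z,-y)}2-\ell y\Big)
\]
is a bounded subharmonic function in $|z|<r_0$.

\begin{lemma}\label{envelope}
We have $U=L$ on the real axis, and
\begin{equation}\label{obstacle}
U(z)\le\big(L(z)-c\,\Re\sqrt{-z}\big)_+\qquad\text{near }0.
\end{equation}
\end{lemma}

\begin{proof}
Letting $y\to0$ shows that $U\le L$. For $\Im z>0$, \eqref{affine} and convexity give $L(z,y)\ge L(z)+\ell y$ for all $|y|<y_0$. Let $z$ tend vertically to a real point $\theta$. Using upper semicontinuity on the left and \eqref{riesz} on the right, we get $L(\theta,y)\ge L(\theta)+\ell y$. Since $L(\theta,-y)=L(\theta,y)$, it follows that $U(\theta)=L(\theta)$.

For $z\in\Omega$ and $0<y<H(z)$, \eqref{affine} shows that the expression defining $U$ equals $\max(L(z),\ell y)-\ell y$. Letting $y\to H(z)$ gives \eqref{obstacle} in $\Omega$. On $[0,r_0)$, \eqref{obstacle} reduces to $U\le L$.
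\end{proof}

\subsection{Proof of Theorem \ref{zeroonegeneral}}

We deduce from Lemma \ref{envelope} that $L$ vanishes on a real neighborhood of $0$. The functions involved are bounded, so the maximum principle tolerates an exceptional boundary point at $0$.

\smallskip\noindent\emph{Step 1: $L$ vanishes faster than a square root.}
Since $L=0$ on $(-r_0,0)$, the maximum principle in the coordinate $\sqrt z$ gives $L(z)\le C\,\Re\sqrt z$ near $0$. For $z=re^{i\varphi}$ with $|\varphi|\le\pi$ and $r>0$ small, \eqref{obstacle} becomes
\[
U(z)\le\sqrt r\,\big(C\cos(\varphi/2)-c\sin(|\varphi|/2)\big)_+.
\]
So there is $\varphi_0<\pi$ such that $U\le0$ for $|\varphi|\ge\varphi_0$. Choose $\gamma\in(\frac12,1)$ with $\gamma\varphi_0<\pi/2$. The maximum principle in a small sector $|\varphi|<\varphi_0$ gives $U\le C\,\Re z^\gamma$ there. Hence $L(\theta)\le C|\theta|^\gamma$ for small real $\theta\ne0$. Comparing $L$ with a multiple of $\Re(-iz)^\gamma$ in a small upper half disk, and using symmetry, we obtain
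\begin{equation}\label{holder}
L(z)\le C|z|^\gamma .
\end{equation}
By the sub-mean value inequality this holds at $z=0$ too.

\smallskip\noindent\emph{Step 2: $L$ vanishes past the endpoint.}
We use a barrier, as in the non-degeneracy estimates for free boundary problems. For $|z|\le r$ we have $\Re\sqrt{-z}\ge|\Im z|/(2\sqrt r)$. Replace $L$ and $U$ by $\frac2{c\sqrt r}L(rz)$ and $\frac2{c\sqrt r}U(rz)$, where $c$ is the constant in \eqref{obstacle} and $r$ is small. By \eqref{obstacle} and \eqref{holder}, on the closed unit disk we now have
\[
0\le L\le\tfrac18,\qquad U\le(L-|\Im z|)_+,\qquad U=L\ \text{ on }[-1,1].
\]
Suppose that $L(\theta_1)>0$ for some $\theta_1\in[-\frac12,\frac12]$. Consider the harmonic function $P(z)=\frac12\Re(z-\theta_1)^2$. On the interval $|\theta-\theta_1|\le\frac12$, the upper semicontinuous function $L-P$ attains a maximum $M>0$ at some point $\theta_*$. This point is not an endpoint, since $P=\frac18$ at the endpoints.

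On the circle $|z-\theta_1|=\frac12$, with $t=|\Im z|\le\frac12$, we have
\[
P+\tfrac t2=\tfrac18-t^2+\tfrac t2\ge\tfrac18\ge L.
\]
The maximum principle in each half disk gives $L\le M+P+\frac12|\Im z|$. Hence $U\le(M+P-\frac12|\Im z|)_+$. Near $\theta_*$ the expression in parentheses is positive, so there
\[
U-P\le M-\tfrac12|\Im z|,\qquad\text{while}\qquad(U-P)(\theta_*)=M.
\]
This contradicts the sub-mean value inequality for $U-P$ at $\theta_*$. So $L=0$ on $[-\frac12,\frac12]$, and $0$ is an interior point of $Z$.\qed

\subsection{Proof of Corollary \ref{opuc}}

In the coordinates used in Lemma \ref{strip}, $R_u$ is diagonal with entries $e^{\pm2\pi iu}$. For $|b|<1$, the matrix
\[
M(b)=(1-|b|^2)^{-1/2}\begin{pmatrix}1&-\bar b\\-b&1\end{pmatrix}
\]
represents an element of $\SL(2,\R)$, and $M(be^{4\pi iu})=R_{-u}M(b)R_u$. Up to a scalar of modulus one, the Szeg\H o transfer matrix $T_n(\zeta)$ at $\zeta=e^{4\pi i\vartheta}$ is the product of the matrices $M(a_k)R_\vartheta$, $0\le k<n$ (see \cite{S}).

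Let $X$ be the closed subgroup of $\T^d\times\T$ generated by $(\alpha,\beta)$, and let $f$ be the translation by $(\alpha,\beta)$, which is strictly ergodic on $X$. Put $A_\theta(x,u)=M(a(x))R_{u+\theta}$. Combining adjacent rotations in the product, we find
\[
\|T_n(\zeta)\|=\|A_{\theta,n}(x,u)\|\qquad\text{for }\theta=\vartheta-u-\beta/2,
\]
for every $(x,u)\in X$ and every $y$.

Since $\beta$ is irrational, the coordinate $u$ is non-constant on the identity component of $X$. It therefore has non-zero degree along some circle subgroup. As $M\circ a$ is homotopic to a constant, $\deg A_\theta\ne0$ for the action of this subgroup. By \eqref{HAB}, which is valid over any base and equally for $AR_\theta$, the exponent is not identically zero. By Theorem \ref{zeroonegeneral} it is positive for almost every $\theta$. The Haar measure of $X$ projects to that of $\T^d$. So for almost every $x$, the limit of $\frac1n\ln\|T_n(\zeta)\|$ exists and is positive for Lebesgue almost every $\zeta$.

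The rest is the usual spectral averaging argument. Fix such an $x$. The measures $\sigma_y$ of the statement form an Aleksandrov family, so $\int\sigma_y\,dy$ is Lebesgue measure \cite{S}. For almost every $y$, the limit above thus exists and is positive at $\sigma_y$-almost every $\zeta$. By Ruelle's deterministic form of the Oseledets theorem \cite{Ru}, each non-zero vector then either grows or decays exponentially under $T_n(\zeta)$.

The orthonormal polynomials satisfy $\sqrt2\,|\varphi_n(\zeta)|=\|T_n(\zeta)(1,1)^T\|$, and $\sum n^{-2}|\varphi_n(\zeta)|^2<\infty$ for $\sigma_y$-almost every $\zeta$. So they decay exponentially at $\sigma_y$-almost every $\zeta$. At such a point, $\sigma_y(\{\zeta\})=(\sum|\varphi_n(\zeta)|^2)^{-1}>0$.\qed

\appendix

\section{Subharmonic functions near a density point}\label{app}

Here we prove Proposition \ref{subharmonic}. We write $D(a,s)$ for the closed disk of center $a$ and radius $s$.

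\begin{lemma}\label{twoconstants}
There is an absolute constant $\gamma\in(0,1)$ with the following property. Let $a\in\R$ and $M\ge0$. Let $u\le M$ be continuous on $D(a,2s)$ and subharmonic in its interior. If $u\le0$ on a subset of $[a-s,a+s]$ of measure at least $s$, then $u\le2^{-\gamma}M$ on $D(a,s)$.
\end{lemma}

\begin{proof}
We may assume $a=0$ and $s=1$. Seen from any point of $K=D(i/2,1/4)$, the harmonic measure of the upper half of $D(0,2)$ has density bounded below on $[-1,1]$. So $u\le(1-c)M$ on $K$. The maximum principle in $D(0,2)\setminus K$ then gives $u\le(1-c')M$ on $D(0,1)$, with $c'>0$ absolute.
\end{proof}

\begin{proof}[Proof of Proposition \ref{subharmonic}]
The sets
\[
F_j=\{a\in\R:\ |Z\cap[a-s,a+s]|\ge\tfrac32s\ \text{ for all }0<s\le1/j\}
\]
are closed, and their union contains every density point of $Z$. For a closed set $F$ and almost every $\theta_0\in F$, the Marcinkiewicz integral
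\[
\eta(r)=\int_{|\theta-\theta_0|<r}\frac{\dist(\theta,F)^\gamma}{|\theta-\theta_0|^{1+\gamma}}\,d\theta
\]
is finite \cite[Chapter I]{St}. Indeed, for fixed $\theta$ the integrand has integral at most $2/\gamma$ over $\theta_0\in F$. When it is finite, $\eta(r)\to0$ as $r\to0$.

We prove the proposition at every point $\theta_0$ of a set $F=F_j$ where $\eta$ is finite. Take $\theta_0=0$, and shrink $D$ so that $D=D(0,r_0)$ with $r_0\le1/j$. We drop the index $n$, which is always assumed large. Put
\[
M=\max_{z\in D}\frac{v(z)}{t+|z|},\qquad
J(r)=\int_{-r}^r\frac{v(\theta)}{(t+|\theta|)^2}\,d\theta\quad(0<r\le r_0/4).
\]
We will bound each of these quantities in terms of the other. The constants do not depend on $n$ or $r$.

\smallskip\noindent\emph{Step 1: $J$ in terms of $M$.}
Let $|\theta|\le r$ and $\varrho=t+|\theta|$. Let $a$ be a point of $F$ closest to $\theta$, and put $\delta=|a-\theta|$. Since $0\in F$, we have $\delta\le|\theta|$. Hence $\theta\in D(a,\varrho)\subset D(0,3\varrho)\subset D$.

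On $D(a,\varrho)$, the function $u=v-2\kappa\sqrt{t\varrho}$ is at most $4\varrho M$. By hypothesis (1), $u\le0$ on $Z\cap D(a,\varrho)$ outside a set of measure $\kappa t$. Since $a\in F$, Lemma \ref{twoconstants} applies successively with $s=\varrho/2,\varrho/4,\dots$, as long as $s\ge\delta+2\kappa t$. All the disks $D(a,s)$ so obtained contain $\theta$. Therefore
\[
v(\theta)\le2\kappa\sqrt{t\varrho}+CM\varrho\Big(\frac{\delta+2\kappa t}\varrho\Big)^\gamma .
\]
Dividing by $\varrho^2$ and integrating over $\theta$, we get
\begin{equation}\label{JM}
J(r)\le8\kappa+CM\big(\eta(r)+\kappa^\gamma\big).
\end{equation}

\smallskip\noindent\emph{Step 2: $M$ in terms of $J$.}
Let $\omega_z^r$ be the harmonic measure of the upper half of $D(0,r)$, and let $\Gamma_r$ be the semicircle in its boundary. In this half disk,
\begin{equation}\label{poisson}
v(z)\le\frac1\pi\int_{-r}^r\frac{\Im z}{|z-\theta|^2}\,v(\theta)\,d\theta+\int_{\Gamma_r}v\,d\omega_z^r .
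\end{equation}
For $|z|\le r/2$, the density of $\omega_z^r$ on $\Gamma_r$ with respect to arclength is at most $C\,\Im z/r^2$.

Let $t\le s\le r/4$. Since $v$ is non-negative, symmetric and subharmonic, its maximum on $D(0,s)$ is at most $Cs^{-2}$ times its area integral over the upper half of $D(0,2s)$. The area integral of $\Im z/|z-\theta|^2$ over that region is at most $Cs^3/(s+|\theta|)^2$. So \eqref{poisson} and the uniform bound on $v$ give
\[
\max_{D(0,s)}v\le Cs\big(J(r)+1/r\big).
\]
For $|z|\le r/4$ we use this with $s=\max(t,|z|)$, and for $|z|>r/4$ we use the uniform bound on $v$. We obtain
\begin{equation}\label{MJ}
M\le CJ(r)+C/r.
\end{equation}

\smallskip\noindent\emph{Step 3: conclusion.}
Insert \eqref{JM} in \eqref{MJ}, for one fixed $r$ with $\eta(r)$ small. For large $n$, the term containing $M$ on the right can be absorbed on the left. So $M$ is bounded independently of $n$. Returning to \eqref{JM}, we get $\limsup_{n}J(r)\le C\eta(r)$ for \emph{every} $r\le r_0/4$.

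Now apply \eqref{poisson} at $z=it$. Since $L$ is harmonic and non-negative, $\int_{\Gamma_r}L\,d\omega^r_{it}\le L(it)$. Hence
\[
\frac{v(it)-L(it)}t\le J(r)+\frac C{r^2}\int_{\Gamma_r}(v-L)_+\,|dz|.
\]
The last integral tends to $0$ as $n\to\infty$, by hypothesis (2) and dominated convergence. So the upper limit of the left side is at most $C\eta(r)$. Letting $r\to0$ completes the proof.
\end{proof}

\end{document}
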